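\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\newcommand\eee{\mathbf{e}}
\newcommand\RRR{\mathbb{R}}
\newcommand\CCC{\mathbb{C}}
\newcommand\ZZZ{\mathbb{Z}}
\newcommand\Nil{\text{\rm Nil}^3}
\newcommand\Cyl{\mathcal{Z}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\allowdisplaybreaks
\begin{document}

\title[Embedded minimal surfaces in the Heisenberg group]
{Embedded minimal surfaces of genus zero and of finite total curvature
in the three dimensional Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Heisenberg group, minimal surface, finite total curvature, catenoid}
\subjclass[2020]{53A10, 53C42}

\begin{abstract}
Vertical planes are shown to be the only complete embedded minimal
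surfaces of finite total curvature in the three dimensional Riemannian
Heisenberg group. For the larger class of complete minimal surfaces with
quadratic curvature decay and quadratic area growth, the analogue of the
L\'opez--Ros theorem is proved: the embedded ones of genus zero are the
vertical planes and the horizontal catenoids.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Nil$ be the group of real unipotent upper triangular $3\times3$
matrices, identified with $\RRR^3$ by exponential coordinates and given
the left invariant metric
$$
dx^2+dy^2+\theta^2,\qquad \theta=dz+\tfrac12(y\,dx-x\,dy).
$$
The preimage of a straight line under $(x,y,z)\mapsto(x,y)$ is a flat
minimal surface, called a {\it vertical plane}.

Kim, Koh, Lee, Shin and Yang \cite{KKLSY} extended Catalan's theorem to
$\Nil$ by classifying its ruled minimal surfaces. Our subject is the
global counterpart of such characterizations. In $\RRR^3$ it rests on
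Osserman's theory of finite total curvature \cite{O}, \cite{JM}, and on
the theorem of L\'opez and Ros \cite{LR} that the plane and the catenoid
are the only complete embedded minimal surfaces of finite total curvature
and genus zero. A theory of finite total curvature also exists in
$\mathbb H^2\times\RRR$, see \cite{HR}, \cite{HNST}. In $\Nil$, Daniel
and Hauswirth \cite{DH} constructed embedded minimal annuli called
horizontal catenoids, and Manzano \cite{M} recently proved that entire
minimal graphs have infinite total curvature, settling a conjecture of
\cite{MaPR}. We know of no earlier description of complete minimal
surfaces of finite total curvature in $\Nil$ without a graph or stability
assumption, nor of a uniqueness theorem for the horizontal catenoids.

Let $K$ be the Gauss curvature of a complete minimal surface and $r$ the
intrinsic distance from a fixed point. Borrowing a term from \cite{S}, we
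call the surface {\it regular at infinity} if, for some constant $C$,
$$
r^2|K|\le C\quad\text{and}\quad
\operatorname{Area}\{r<R\}\le CR^2\ \text{ for all }R.
$$
For embedded minimal surfaces in $\RRR^3$ this is equivalent to finite
total curvature \cite{MePR}. In $\Nil$ it turns out to be strictly weaker.

The first part of the paper describes the ends of these surfaces. We show
in \S\ref{ss:ends} that the surfaces are properly immersed and
conformally finite, and that their ends are finitely sheeted graphs of at
most logarithmic growth over vertical planes. Theorem \ref{thm:ftc} then
gives an Osserman theorem and a Jorge--Meeks formula, and shows that
{\it a complete embedded minimal surface of finite total curvature is a
vertical plane}, whatever its topology. This contains the result of
\cite{M} just quoted.

The second part proves Theorem \ref{thm:main}: {\it a complete embedded
minimal surface of genus zero which is regular at infinity is a vertical
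plane or a horizontal catenoid}. We follow the strategy of \cite{LR}. The
role of the L\'opez--Ros deformation is played by the boosts of the
Lorentz space $\mathbb L^3$, whose action on nowhere vertical minimal
surfaces of $\Nil$ is known from \cite{D2}, \cite{FM}, \cite{L},
\cite{M}. The new difficulty is that an end of logarithmic growth is not
a perturbation of a Euclidean end, because its rescalings converge to
solutions of an equation which is still nonlinear. We classify these
limits using the sliding method \cite{BN}. This yields both the
uniqueness of the annuli and a maximum principle at infinity in the sense
of \cite{LaR}.

\section{Minimal surfaces regular at infinity}

All surfaces are connected and oriented, and embedded means injectively
immersed. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the
point, and $a\approx b$ if $a\lesssim b\lesssim a$.

\subsection{Coordinates and isometries}
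We use the coordinates $(x,y,\zeta)$ with $\zeta=z-xy/2$, so that
$\theta=d\zeta+y\,dx$. The rotations about the $z$-axis, the translations
in $x$ and in $\zeta$, and the maps
$$
\tau_b(x,y,\zeta)=(x,y+b,\zeta-bx)
$$
are isometries. Let $\eee_1,\eee_2,\eee_3$ be the frame dual to
$dx,dy,\theta$. For a minimal surface $\Sigma$, let $N=(N_1,N_2,N_3)$ be
the unit normal in this frame, $\nu=N_3$, $A$ the shape operator and $T$
the tangential part of $\eee_3$. The compatibility equations \cite{D1}
and the Jacobi equation of $\nu$ give
\begin{equation}\label{eq:basic}
K=\tfrac14-\nu^2-\tfrac12|A|^2,\qquad |\nabla T|\le(|A|+1)|\nu|,\qquad
\Delta\nu=(2K+\nu^2)\nu,
\end{equation}
and $\nabla\nu=-AT-\frac12JT$, where $J$ is a rotation by a right angle.
Since $|T|^2=1-\nu^2$, it follows that
\begin{equation}\label{eq:K}
(1-\nu^2)(K+\nu^2)=-|\nabla\nu|^2-\langle\nabla\nu,JT\rangle .
\end{equation}
As vertical planes are minimal, every linear function of $(x,y)$
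satisfies the strong maximum principle on $\Sigma$. In particular there
are no closed minimal surfaces.

\subsection{A Lorentzian deformation}
Let $X=(x,y,\zeta)$ be a conformal immersion, $w=u+iv$ a local coordinate
and $*du=dv$. Then $X$ is minimal if and only if it is critical for
$\int|dx|^2+|dy|^2+|\theta|^2$, that is,
$$
d{*\theta}=0,\qquad d{*dx}=*\theta\wedge dy,\qquad d{*dy}=dx\wedge*\theta .
$$
So we may define functions $p,q,\xi,\eta$ locally, with $x=p+q$ and
$\zeta=\xi+\eta$, by
$$
2dp=dx+*\theta,\quad 2dq=dx-*\theta,\quad
d\xi=-{*dp}-y\,dp,\quad d\eta=*dq-y\,dq .
$$
Minimality and conformality now read
\begin{equation}\label{eq:pq}
d{*dp}=dp\wedge dy,\quad d{*dq}=-dq\wedge dy,\quad
d{*dy}=-2\,dp\wedge dq,\quad y_w^2=-4p_wq_w ,
\end{equation}
and the induced metric is $4(|p_w|+|q_w|)^2|dw|^2$. Hence
\begin{equation}\label{eq:boost}
X_\lambda=(\lambda p+\lambda^{-1}q,\ y,\ \lambda\xi+\lambda^{-1}\eta),
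\qquad\lambda>0,
\end{equation}
is again a conformal minimal immersion. Where $\nu\ne0$, the map
$(x,y,p-q)$ is the dual surface in $\mathbb L^3$ of \cite{L}, and
\eqref{eq:boost} corresponds to a boost fixing the $y$-axis.

\subsection{Weierstrass data}
Put $f=p_w$ and $g=y_w/2f$, so that $q_w=-fg^2$. The $(1,0)$ parts of
$dx,dy,\theta$ are
\begin{equation}\label{eq:weier}
f(1-g^2)\,dw,\qquad 2fg\,dw,\qquad if(1+g^2)\,dw .
\end{equation}
Thus the length element is $2|f|(1+|g|^2)|dw|$ and
$g=-(N_1+iN_3)/(1+N_2)$. The critical points of $y$ are the zeros and
poles of $g$. Where $g\ne\infty$ we have $f\ne0$, and \eqref{eq:pq} is
equivalent to
\begin{equation}\label{eq:fg}
f_{\bar w}=-2|f|^2\Im g,\qquad g_{\bar w}=2i(\Im g)^2\bar f .
\end{equation}
This is a form of the representation in \cite{D2}. The data of
$X_\lambda$ are $(\lambda f,g/\lambda)$. Differentiating \eqref{eq:fg}
shows that $Q\,dw^2$, where $Q=fg_w$, is holomorphic (it is a multiple of
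the Abresch--Rosenberg differential), and that
\begin{equation}\label{eq:logf}
(\log f)_{w\bar w}=iQ\bar f/f+2|f|^2(\Im g)^2 .
\end{equation}
Reversing the orientation exchanges $(p,\xi)$ with $(q,\eta)$ and
replaces $(f,g,Q)$ by $(-\bar f\bar g^2,-1/\bar g,-\bar Q)$.

Where $g\ne\infty$ we have $dp^2+(d\xi+y\,dp)^2=4|f|^2|dw|^2$, so locally
$y=W(p,\xi)$. Here $W_p-WW_\xi=2\Re g$ and $W_\xi=2\Im g$. Computing the
Laplacian of $y$ in this metric turns the third equation of \eqref{eq:pq}
into
\begin{equation}\label{eq:W}
(\partial_p-W\partial_\xi)^2W+W_{\xi\xi}=0 .
\end{equation}
This is the Euler--Lagrange equation of
$\int\big((W_p-WW_\xi)^2+W_\xi^2\big)\,dp\,d\xi$. It is elliptic, and it
is invariant under the homotheties of the $(p,\xi)$-plane.

\subsection{A local estimate}

\begin{lemma}\label{lem:local}
There is $\kappa_0>0$ with the following property. Let $\Sigma$ be a
complete minimal surface, $0<\kappa\le\kappa_0$, and $|K|\le\kappa^2$ on
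the intrinsic ball $B(P,2/\kappa)$. Then on $B(P,1/\kappa)$, with
universal constants,
$$
|\nu|\lesssim\kappa,\qquad |dN|\lesssim\kappa^2,\qquad
[K]_{C^{1/2}}\lesssim\kappa^{5/2},\qquad
\operatorname{inj}_\Sigma\gtrsim1/\kappa .
$$
The projection of this ball to the $xy$-plane has diameter
$\gtrsim1/\kappa$.
\end{lemma}

\noindent[Proof] By \eqref{eq:basic},
$\Delta\nu^2\ge2\nu^4-4\kappa^2\nu^2$. Let $d$ be the distance from $P$.
Evaluating at a maximum of $(4\kappa^{-2}-d^2)^2\nu^2$ and using the
Laplacian comparison theorem, as in the Keller--Osserman estimate, we get
$|\nu|\lesssim\kappa$ on $B(P,7/4\kappa)$. Lift to small balls by the
exponential map and multiply lengths by $\kappa$. In harmonic
coordinates, \eqref{eq:basic} then bounds $\nu/\kappa$ in $C^{1,1/2}$. In
the original metric this gives $|\nabla\nu|\lesssim\kappa^2$. Since $A$
is bounded we have $|\nabla T|\lesssim\kappa$, and \eqref{eq:K} gives the
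H\"older bound. At any given point we may rotate so that $N_1=0$ and
$N_2>0$. There $|d\Im g|\lesssim|d\nu|$ and
$g_w=2i(\Im g)_w+\overline{g_{\bar w}}$, so \eqref{eq:fg} yields
$|dN|\lesssim|\nabla\nu|+\nu^2\lesssim\kappa^2$. These estimates hold on
$B(P,3/2\kappa)$.

After a rotation, $|N-\eee_2|\lesssim\kappa$ on this ball. Thus
$|\nabla x|\ge\frac12$, which proves the last assertion, and
$|\nabla y|\lesssim\kappa$. For the injectivity radius it suffices to
exclude a unit speed geodesic loop $\gamma$ of length at most
$\varepsilon/\kappa$, with $\varepsilon$ small. Using $\tau_b$ we may
assume $|y|\lesssim\varepsilon$ on $\gamma$. The functions
$$
\langle\gamma',T\rangle=\zeta'+yx',\qquad
\langle\gamma',JT\rangle=\pm x'+O(\kappa)
$$
have mean value $O(\varepsilon+\kappa)$ because $\gamma$ is closed. They
vary by $O(\varepsilon)$ because $|\nabla T|\lesssim\kappa$. But their
squares add up to $1-\nu^2$, which is absurd for small $\varepsilon$ and
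$\kappa_0$. \qed

\subsection{Regular ends}\label{ss:ends}
Let $\Cyl=\CCC/2\pi\ZZZ$, with the coordinate $w=u+iv$. We call an end
{\it regular} if it is conformally $\{v\ge0\}\subset\Cyl$ and, after a
rotation about the $z$-axis, there are $C,\delta>0$ with
\begin{equation}\label{eq:reg}
|fg|\le C,\qquad |\nabla\log f|\le C,\qquad
|f(w+it)|\ge C^{-1}e^{\delta t}|f(w)|\quad(t\ge0).
\end{equation}
Derivatives on $\Cyl$ refer to its flat metric. Note that then $g\to0$,
that is, $N\to\eee_2$. We will use the following consequence of Huber's
theorem \cite{H} and \cite[Lemma 9.6]{O}.

\smallskip\noindent
(F) {\it Let $\pi$ be a local diffeomorphism from a surface with compact
boundary to $\RRR^2$ which induces a complete metric. Then the surface
has finite topology, and near each end $\pi$ is a finite covering of the
exterior of a disc.}

\begin{prop}\label{prop:ends}
A complete minimal surface which is regular at infinity is conformally a
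closed Riemann surface with finitely many points removed. Each of its
ends is regular, with $|f|\approx r$.
\end{prop}

\noindent[Proof] By Lemma \ref{lem:local}, for large $r$ we have
$|\nu|\lesssim1/r$, $|dN|\lesssim1/r^2$ and
$\operatorname{inj}\gtrsim r$. Fix a small $\varepsilon$. By the area
bound, each shell $\{2^j\le r\le2^{j+1}\}$ is covered by a bounded number
of balls of radius $\varepsilon2^j$. In particular there are finitely
many ends. Two points of a connected subset of $\{r\ge R\}$ are joined by
a chain of distinct balls of these covers, so the oscillation of $N$ on
such a set is $\lesssim1/R$.

A bounded component of $\{r>R\}$ projects into a disc of radius $R$ in
the $xy$-plane, by the maximum principle. So the last assertion of Lemma
\ref{lem:local} gives $c_0>0$ such that, when $r(P)$ is large,
\begin{equation}\label{eq:escape}
P\ \text{is joined to infinity inside}\ \{r>c_0\,r(P)\}.
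\end{equation}
Hence, on a given end $E$ and after a rotation,
$|N-\eee_2|\lesssim1/r$. It follows that $|g|\lesssim1/r$,
$|\nabla y|\lesssim1/r$ and $|y|\lesssim\log r$. Near infinity the metric
$dx^2+d\zeta^2$ is therefore at least a constant times $(\log r)^{-2}$
times the induced metric, so it is complete. By (F) we may take $E$ to be
an annulus. Quadratic area growth implies parabolicity, so $E$ is
conformally $\{v\ge0\}$.

We claim that $r|dw|\approx1$, where $|dw|$ is the norm in the induced
metric. The balls above, and their doubles, have uniformly controlled
isothermal coordinates. The lift of $w$ to such a ball is univalent and
takes no two values differing by $2\pi$. Koebe's theorems show that
$r|dw|\lesssim1$ and that $r|dw|$ changes by a bounded factor from one
ball to an adjacent one. Given $P\in E$, put $R=2r(P)$ and choose a loop
$\sigma\subset\{R\le r\le2R\}$ separating $\partial E$ from infinity.
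Then $P$ is on the inner side of $\sigma$, and $r\lesssim R$ on that side
by \eqref{eq:escape}. Again by \eqref{eq:escape}, a path in
$\{r\approx R\}$ joins $P$ to $\sigma$. This path and $\sigma$ lie in a
connected union of boundedly many balls. Since $\sigma$ winds around the
cylinder, $r|dw|\gtrsim1$ somewhere in this union, and hence at $P$.

Thus $|f|\approx r$ and $fg$ is bounded. On a unit disc about $w_0$ the
pair $(f/|f(w_0)|,|f(w_0)|g)$ is a bounded solution of \eqref{eq:fg}, so
all its derivatives are bounded in the interior. This bounds
$\nabla\log f$. Finally, a path reaching height $v$ crosses all lower
circles. So $I(v)=\int_0^v|f(it)|\,dt$ satisfies $I'\approx I$ for large
$v$, which gives the last inequality of \eqref{eq:reg}. \qed

\begin{lemma}\label{lem:reg}
On an end satisfying \eqref{eq:reg} the following hold.
\begin{itemize}
\item[(1)] Near infinity, $(x,\zeta)$ is a covering of the exterior of a
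disc, of finite degree $m\ge1$, and $|y|\lesssim\log|(x,\zeta)|$. The
winding number of $f$ along the circles $v=\text{const}$ is $-m$.
\item[(2)] The functions $p,q,\xi,\eta$ are single valued, and $q,\eta$
have finite limits.
\item[(3)] $Q=c+O(e^{-v})$ for a constant $c$.
\item[(4)] If $c=0$ and $y$ is not constant, then, with $s=e^{iw}$,
$$
f=s^{-m}(\alpha+o(1)),\quad g=s^n(\beta+o(1)),\quad
y=y_\infty+\Re(\gamma s^{n-m})+o(|s|^{n-m}),
$$
where $n>m$ and $\alpha\beta\gamma\ne0$.
\end{itemize}
\end{lemma}

We call $m$ the {\it multiplicity}. The end is {\it planar} if $c=0$ and
{\it catenoidal} otherwise.

\medskip
\noindent[Proof] We have $|y|\lesssim1+v$, so
$dx^2+d\zeta^2\gtrsim(1+v)^{-2}|f|^2|dw|^2$ near infinity. Now (F) gives
the covering, and $|(x,\zeta)|\gtrsim e^{\delta v/2}$. Since
$2f\,dw$ is asymptotic to $dx-i\theta$, which differs from $d(x-i\zeta)$
by a shear, $f$ has winding number $-m$. This proves (1). The closed
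forms $dq$ and $d\eta$ are $O((1+v)/|f|)$, which proves (2). By the
interior estimates used above, the holomorphic function $Q$ is bounded,
which proves (3).

Let $c=0$. We first show that $fg\to0$. For any divergent sequence $w_j$,
the {\it rescaled translates}
$$
\big(f(\cdot+w_j)/|f(w_j)|,\ |f(w_j)|\,g(\cdot+w_j)\big)
$$
subconverge to a solution $(\hat f,\hat g)$ of \eqref{eq:fg} on $\Cyl$
with $\hat g_w=0$, and $\hat g\to0$ as $v\to\infty$. So $\Im\hat g$ has
mean zero on each circle $v=\text{const}$, and vanishes somewhere on it.
At these points the antiholomorphic function $\hat g_{\bar w}$ vanishes,
by \eqref{eq:fg}. Hence $\hat g\equiv0$, as required.

Let $M(v)$ be the supremum of $|fg|$ above height $v$. We have
$|\nabla g|\lesssim(e^{-v}+|fg|^2)/|f|$. Integrating from infinity and
using \eqref{eq:reg}, we get $M\lesssim e^{-v}+M^2$, so
$M\lesssim e^{-v}$. Then \eqref{eq:fg} gives $|f_{\bar s}|\lesssim|f|$
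and $|g_{\bar s}|\lesssim|g|$ on the punctured disc. By the similarity
principle \cite{V}, each of $f$ and $g$ is a holomorphic function times a
function which is continuous and nonzero on the whole disc. Both grow at
most like a power of $1/|s|$, so they have expansions of the stated form,
and $n>m$ because $fg\to0$. Integrating $y_w=2fg$ gives the expansion of
$y$. \qed

\medskip
In particular, a surface regular at infinity is properly immersed.

\begin{lemma}\label{lem:parallel}
If $\Sigma$ is embedded and regular at infinity, then all its ends have
multiplicity one and their limit normals are parallel.
\end{lemma}

\noindent[Proof] The sheets of an end over a large circle are permuted
cyclically and are ordered by $y$, so there is only one. Let $E$ be an
end with $N\to\eee_2$. Suppose that $E'$ has a limit normal not parallel
to $\eee_2$, and let $(x',y',\zeta')$ be rotated coordinates adapted to
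$E'$. For large $R$, lift the segment $\zeta'=R$, $|x'|\le\log^2R$ to
$E'$. Along this arc $\zeta=R+O(\log^4R)$, and the values of $y$ at the
two endpoints have opposite signs and are of size $\log^2R$. On the arc
of $E$ with the same $(x,\zeta)$ we have $|y|\lesssim\log R$. So the two
arcs meet, a contradiction. \qed

\subsection{Finite total curvature}

\begin{thm}\label{thm:ftc}
Let $\Sigma$ be a complete minimal surface immersed in $\Nil$ with
$\int_\Sigma|K|<\infty$. Then $\Sigma$ is regular at infinity, and hence
proper and conformally finite. Each end is asymptotic, with a finite
multiplicity $m_j$, to a vertical plane, and
$$
\int_\Sigma K=2\pi\Big(\chi(\Sigma)-\sum_jm_j\Big).
$$
If these planes are parallel, in particular if $\Sigma$ is embedded or
has one end, then $\Sigma$ is a vertical plane.
\end{thm}

\noindent[Proof] Finite total curvature implies quadratic area growth
\cite{Ha}. We claim that $r^2K\to0$. Suppose that
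$r^2|K|\ge\varepsilon>0$ at a divergent sequence $P_j$. Put
$d_j=r(P_j)/2-\operatorname{dist}(P_j,\cdot)$, and let $P_j'$ maximize
$d_j^2|K|$ on $\{d_j\ge0\}$. Then $|K|\le\kappa_j^2$ on
$B(P_j',2/\kappa_j)\subset\{d_j\ge0\}$, where
$\kappa_j^2=C_\varepsilon|K(P_j')|$. If $\kappa_j\le\kappa_0$, Lemma
\ref{lem:local} bounds the H\"older norm of $K$ and the injectivity
radius at the scale $1/\kappa_j$. If $\kappa_j>\kappa_0$, then
$|A|\lesssim\kappa_j$ by \eqref{eq:basic}, and the same bounds follow
from the usual interior estimates for minimal surfaces. In either case
the integrals of $|K|$ over these divergent balls have a positive lower
bound. This is a contradiction, and the claim follows.

So $\Sigma$ is regular at infinity. On an end, with the flat Laplacian,
$$
\Delta\log|f|=-4|f|^2(1+|g|^2)^2K-\Delta\log(1+|g|^2)\longrightarrow0 .
$$
Since $f$ has nonzero winding number, each circle $v=\text{const}$
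contains a point where $ic\bar f/f=|c|$. At that point \eqref{eq:logf}
gives $\Delta\log|f|\ge4|c|-o(1)$. Hence $c=0$ and the end is planar. The
asymptotics follow from Lemma \ref{lem:reg}(4), and the formula then
follows from the Gauss--Bonnet theorem.

If the planes are parallel, we may assume that they are level sets of
$y$. Then $y$ extends continuously to the conformal compactification. If
$y$ were not constant, it would have no maximum in $\Sigma$, and none at
a puncture by Lemma \ref{lem:reg}(4). So $y$ is constant. For embedded
surfaces the planes are parallel by Lemma \ref{lem:parallel}. \qed

\section{A characterization of the horizontal catenoids}

We now study catenoidal ends of multiplicity one, and then apply the
deformation \eqref{eq:boost} to embedded surfaces of genus zero.

\subsection{Limits of a catenoidal end}
A {\it model} is a solution $(f,g)$ of \eqref{eq:fg} on the whole of
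$\Cyl$ which satisfies \eqref{eq:reg} and for which $y$ is single valued,
$f$ has winding number $-1$, and $Q$ is a nonzero constant $c$. The forms
$dp$ and $d\xi$ decay exponentially as $v\to-\infty$. So $\Pi=(p,\xi)$ is
single valued, and we normalize it to tend to $0$ as $v\to-\infty$.

Models are preserved by translating $w$, by replacing $(f,g)$ with
$(\lambda f,g/\lambda)$, and by adding a constant to $y$. The last two
operations act on $\Pi$ by a homothety and by a shear. We can therefore
move any point to $w=0$ and arrange that $|f(0)|=1$ and $y(0)=0$. For
fixed $C,\delta,c$, the models so normalized form a compact family in
$C^\infty_{\rm loc}$. The constants below depend only on this family.

\begin{lemma}\label{lem:model}
For every model, $\Pi$ is a diffeomorphism of $\Cyl$ onto
$\RRR^2\setminus\{0\}$, so that $y=W(p,\xi)$ globally. Moreover
$y\to+\infty$ at one end of $\Cyl$ and $y\to-\infty$ at the other. If the
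model is {\rm positive}, that is, $y\to+\infty$ as $v\to+\infty$, then
$$
pW_p+\xi W_\xi\approx1 .
$$
\end{lemma}

\noindent[Proof] The map $\Pi$ is a local diffeomorphism. As in Lemma
\ref{lem:reg}(1), near $v=+\infty$ it is a covering of degree one of the
exterior of a disc. It is proper over $\RRR^2\setminus\{0\}$, so each
nonzero point has exactly one preimage. If $\Pi$ vanished somewhere, the
images of points near $v=-\infty$ would have a second preimage. This
proves the first assertion.

Since $c\ne0$, the function $y$ is constant on no model. The maximum
$M(v)$ of $y$ on the circle at height $v$ has no local maximum, so it is
monotone near each end. If it had a finite limit, a limit of translates
would be a model with constant $M$, and hence with constant $y$. The
oscillation of $y$ on the circles is bounded, so $y\to\pm\infty$ at each
end. The signs are opposite by the maximum principle. A model is positive
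if and only if the minimum of $y$ on some circle exceeds its maximum on a
lower circle. So positivity is an open condition, as is its negation, and
the normalized positive models form a compact family.

For a normalized positive model there is a circle $v=v_1>0$ on which
$y>0$, and then $y>0$ above it. The same circle works for nearby models,
and $\Pi$ is uniformly bounded below it. Also $|\Pi(0)|\gtrsim1$ by
compactness. Hence there is $\Lambda\ge1$ such that
$$
W(tP)>W(P)\qquad\text{for all }t>\Lambda,
$$
for all $P\ne0$ and all positive models. Take the least such $\Lambda$.
If $\Lambda>1$, compactness gives a positive model for which
$W(\Lambda P)\ge W(P)$ everywhere, with equality at some point. Both
sides solve \eqref{eq:W}, so they coincide by the strong maximum
principle. This contradicts $W\to+\infty$ at infinity. Thus $\Lambda=1$
and $pW_p+\xi W_\xi\ge0$. This function solves the linearization of
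\eqref{eq:W} and does not vanish identically, so it is positive. It is
unchanged by normalization, so compactness gives the uniform bounds. \qed

\subsection{Radial graphs}\label{ss:radial}
Away from the $y$-axis, introduce coordinates $(y,\vartheta,\rho)$ by
$$
x=e^\rho\cos\vartheta,\qquad \zeta+yx=e^\rho\sin\vartheta .
$$
Then $\tau_b$ is a translation in $y$, and a homothety of $(x,\zeta)$ is
a translation in $\rho$. On a {\it radial graph}
$\rho=\rho(y,\vartheta)$ one computes
$dx\wedge\theta=e^{2\rho}a\,dy\wedge d\vartheta$, where
$$
a=\rho_y+\rho_\vartheta\cos^2\vartheta-\sin\vartheta\cos\vartheta,
$$
and the area density is
$\big(e^{4\rho}a^2+e^{2\rho}(1+\rho_\vartheta^2)\big)^{1/2}$. The form
$dx\wedge\theta$ is closed, so we may subtract it. Thus minimal radial
graphs with $a>0$ are the critical points of the Lagrangian
\begin{equation}\label{eq:lag}
\frac{1+\rho_\vartheta^2}{a+\sqrt{a^2+e^{-2\rho}(1+\rho_\vartheta^2)}}
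=\mathcal L+O(e^{-2\rho}),\qquad
\mathcal L=\frac{1+\rho_\vartheta^2}{2a}.
\end{equation}
Note that $\mathcal L$ involves neither $y$ nor $\rho$, and that its
Hessian in $\nabla\rho$ is positive definite on the half plane $a>0$.

By Lemma \ref{lem:model}, for a positive model the surface
$(x,y,\zeta)=(p,y,\xi)$ is a radial graph over $\RRR\times S^1$. Implicit
differentiation gives $a=1/(pW_p+\xi W_\xi)\approx1$, and by compactness
all derivatives of $\rho$ are bounded. The functional of \eqref{eq:W}
equals $2\int\mathcal L\,dy\,d\vartheta$, so $\rho$ is critical for
$\mathcal L$.

Now let $E$ be a catenoidal end of multiplicity one. Its rescaled
translates, with $y$ replaced by $y-y(w_j)$, subconverge to models. By
connectedness, either all of these are positive or none is. In the second
case we rotate by $\pi$ about the $z$-axis and reverse the orientation,
so assume the first. Since $q$ and $\eta$ are bounded, \eqref{eq:reg}
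shows that the corresponding translates of
$$
\big(x,\ \zeta+y(w_j)x\big)/|f(w_j)|
$$
converge smoothly to the map $\Pi$ of the model. It follows that
$y\approx v$ near infinity. Moreover, $E$ is eventually a radial graph
over a half cylinder $\{y\ge y_0\}$, with
\begin{equation}\label{eq:radial}
a\approx1,\qquad \rho\gtrsim y,\qquad
\text{all derivatives of $\rho$ bounded.}
\end{equation}

\subsection{The horizontal catenoids}
We will use that the plane and the cylinder are parabolic for every
uniformly elliptic operator $\dv(B\nabla\,\cdot\,)$ with $B$ symmetric.
Thus bounded solutions on the cylinder are constant. Also, a positive
solution on a half cylinder or on the exterior of a disc is bounded below
by its minimum on the boundary.

\begin{prop}\label{prop:cat}
Every positive model has the form $\rho=ky+\rho_k(\vartheta)$ with $k>0$.
For each $k>0$ there is, up to an additive constant, exactly one critical
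point of $\mathcal L$ of this form with $a>0$. It determines a complete
embedded minimal annulus $\mathcal C_k$ in $\Nil$ which is regular at
infinity.
\end{prop}

\noindent[Proof] The function $\rho_y$ is a bounded solution of the
linearized Euler--Lagrange equation of $\mathcal L$. This equation is
uniformly elliptic and in divergence form, so $\rho_y$ is a constant $k$.
Integrating $a>0$ against $1/\cos^2\vartheta$ is not needed for its sign:
at $\vartheta=\pi/2$ we have $k=a>0$.

Put $b=k-\sin\vartheta\cos\vartheta$. The Euler--Lagrange equation now
says that $\partial\mathcal L/\partial\rho_\vartheta$ is a constant
$\mu$. Solving for $a$, we find that $\mu<\frac12$ and
$$
\rho_k'=\frac1{\cos^2\vartheta}
\left(\sqrt{\frac{b^2+\cos^4\vartheta}{1-2\mu\cos^2\vartheta}}-b\right).
$$
The right side is smooth in $\vartheta$ and strictly increasing in $\mu$.
Its integral over $S^1$ tends to $-\infty$ as $\mu\to-\infty$ and to
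$+\infty$ as $\mu\to\frac12$. So exactly one value of $\mu$ makes
$\rho_k$ periodic.

Given this solution, put $p=e^\rho\cos\vartheta$ and
$\xi=e^\rho\sin\vartheta-yp$, and give the cylinder the complex structure
for which $d\xi+y\,dp=-{*dp}$. Then $f=p_w$ and $g=y_w/2f$ solve
\eqref{eq:fg}, and $g$ has no zero. The translation $y\mapsto y+t$ is
conformal, and it multiplies $f\,dw$ by $e^{kt}$ and $g$ by $e^{-kt}$. It
sends $dq$ to $e^{-kt}dq$ and $d\eta$ to $e^{-kt}(d\eta-t\,dq)$. Hence
these forms have no period, and $X=(p+q,y,\xi+\eta)$ defines a minimal
annulus $\mathcal C_k$. The translations act cocompactly, so the annulus
is conformally $\Cyl$, with $|f|\approx e^{ky}$ and $|g|\approx e^{-ky}$.
Its conformal factor is comparable to $\cosh ky$, and the logarithm of
this factor has bounded derivatives. So $\mathcal C_k$ is complete and
regular at infinity.

It remains to show that the level curves of $y$ are simple. By
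\eqref{eq:weier}, along such a curve the derivative of $x+i(\zeta+yx)$ is
a nonzero real multiple of $ig$. The same holds for $p+i(\xi+yp)$, which
describes a Jordan curve. So $\varphi=\arg g$ changes by $\pm2\pi$ along
the curve. On the universal cover choose a flat coordinate $w$ in which
$g(w+it)=e^{-t}g(w)$. Then $Q$ is constant, while $\varphi$ and $H=fg$
depend only on $u$. From $g_w=g_{\bar w}+ig$ and \eqref{eq:fg} we get
$$
Q=iH+2i|H|^2\sin^2\varphi,\qquad \varphi_u=1+4\sin^2\varphi\,\Re H .
$$
Eliminating $H$ gives
\begin{equation}\label{eq:ode}
\varphi_u^2=1+8\,\Im Q\,\sin^2\varphi-16(\Re Q)^2\sin^4\varphi .
\end{equation}
So the nonconstant analytic function $\varphi$ solves an equation
$\varphi_{uu}=F(\varphi)$. If $\varphi_u$ had a zero, $\varphi$ would be
even about it. This is impossible, since $\varphi$ changes by $\pm2\pi$
over each period. Hence the level curves are convex Jordan curves. \qed

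\medskip
We call the surfaces $\mathcal C_k$, and their isometric images,
{\it horizontal catenoids}. The name and the examples are due to Daniel
and Hauswirth \cite{DH}, who found their annuli by imposing this
equivariance on the Gauss map and integrating an equation of the form
\eqref{eq:ode}. What is new in Proposition \ref{prop:cat} is that the
equivariance is forced.

\subsection{A maximum principle at infinity}

\begin{lemma}\label{lem:infty}
Let $E_1,E_2$ be disjoint regular ends of multiplicity one with limit
normals $\pm\eee_2$.
\begin{itemize}
\item[(1)] If both are planar, then the two limits of $y$ are different.
\item[(2)] If both are catenoidal with $y\to+\infty$, then their radial
functions satisfy $\liminf_{y\to\infty}|\rho_2-\rho_1|>0$.
\end{itemize}
\end{lemma}

\noindent[Proof] (1) Suppose that both limits are $0$. By Lemma
\ref{lem:reg}(4), $|y|\lesssim1/r$ and $|N\mp\eee_2|\lesssim1/r^2$ on
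each end. So, with $\sigma=\zeta+xy$, the ends are graphs
$y=Y_j(x,\sigma)$ over the exterior of a disc, with $Y_j\to0$ and
$(1+|x|)|\nabla Y_j|\to0$. The area density
$\big((1-xY_\sigma)^2+|\nabla Y|^2\big)^{1/2}$ does not involve $Y$. Its
Hessian in $\nabla Y$ tends to the identity as
$(1+|x|)|\nabla Y|\to0$. Hence $|Y_2-Y_1|$ is a positive solution of a
uniformly elliptic equation in divergence form, and it cannot tend to $0$.

(2) We may assume that $h=\rho_2-\rho_1>0$. Subtract the Euler--Lagrange
equations of \eqref{eq:lag}, noting that \eqref{eq:radial} holds along
the segment from $\rho_1$ to $\rho_2$. For large $y$ and some
$\varepsilon>0$ we obtain
$$
|\dv(B\nabla h)|\lesssim e^{-\varepsilon y}(h+|\nabla h|),
$$
where $B$ is symmetric and uniformly elliptic, with bounded derivatives.
The Harnack inequality and interior estimates give
$|\nabla h|\lesssim h$. Thus $\dv(B\nabla h)=Vh$ with
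$|V|\lesssim e^{-\varepsilon y}$.

By comparison of capacities \cite{LSW}, the Dirichlet Green function of
$-\dv(B\nabla\,\cdot\,)$ on $\{y\ge y_1\}$ obeys the same bound as that
of the Laplacian:
$$
G(P,P')\lesssim1+y(P')-y_1+\log^+\frac1{|P-P'|}.
$$
So $\sup_P\int G(P,\cdot)|V|$ is small when $y_1$ is large. Iteration
then yields a solution $h_0$ of $\dv(B\nabla h_0)=Vh_0$ with
$\frac12\le h_0\le2$. Now $\dv\big(h_0^2B\nabla(h/h_0)\big)=0$, so
$h/h_0$ has a positive lower bound. \qed

\subsection{Embedded surfaces of genus zero}
Let $X:\Sigma\to\Nil$ be a complete minimal embedding of genus zero which
is regular at infinity. By Lemma \ref{lem:parallel} we may assume that
all limit normals are $\pm\eee_2$. The loops around the ends generate the
homology of $\Sigma$, so $p,q,\xi,\eta$ are single valued by Lemma
\ref{lem:reg}(2). Thus $X_\lambda$ is defined on $\Sigma$ for all
$\lambda>0$. It has the same function $y$ as $X$, and its ends are
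regular, of multiplicity one and of the same types as those of $X$.

\begin{lemma}\label{lem:embedded}
$X_\lambda$ is an embedding for every $\lambda>0$.
\end{lemma}

\noindent[Proof] We show that the set of such $\lambda$ is closed and
open. A limit $X_\lambda$ of embeddings has no transversal
self-intersection. Two minimal sheets which meet either coincide or cross
transversally at nearby points. Since $X_\lambda$ is proper, it is
therefore a finite covering of a properly embedded, and hence orientable,
surface. It is injective on each end, so filling in the punctures gives
an unbranched covering of a closed orientable surface by the sphere. Such
a covering has degree one. This proves closedness.

Suppose that $X_{\lambda_0}$ is an embedding, $\lambda_j\to\lambda_0$,
and $X_{\lambda_j}(P_j)=X_{\lambda_j}(P_j')$ with $P_j\ne P_j'$. Lemma
\ref{lem:reg}(1) holds uniformly for $\lambda$ near $\lambda_0$. So the
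maps are uniformly proper, and each is injective on a fixed neighborhood
of each end. After passing to a subsequence, $P_j$ and $P_j'$ therefore
diverge in two different ends. Since $y(P_j)=y(P_j')$, there are two
cases. If both ends are planar, they have the same limit of $y$, contrary
to Lemma \ref{lem:infty}(1). Otherwise both are catenoidal, and we may
assume that $y\to+\infty$ on both. On each end, one of the pairs
$(p,\xi)$ and $(q,\eta)$ is bounded. So, by \eqref{eq:boost}, the
coordinates $(\vartheta,\rho)$ of $X_{\lambda_j}(P_j)$ and of
$X_{\lambda_0}(P_j)$ differ by $o(1)$, and likewise at $P_j'$. In view of
\eqref{eq:radial}, this contradicts Lemma \ref{lem:infty}(2) for
$X_{\lambda_0}$. \qed

\begin{thm}\label{thm:main}
A complete embedded minimal surface of genus zero in $\Nil$ is regular at
infinity if and only if it is a vertical plane or a horizontal catenoid.
\end{thm}

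\noindent[Proof] Vertical planes are flat, and horizontal catenoids are
regular at infinity by Proposition \ref{prop:cat}. Conversely, let $X$ be
as above, and suppose that $y$ is not constant.

We first show that $g$ has no zero or pole and that there is no planar
end. Otherwise, after reversing the orientation if necessary, $g$
vanishes at an interior point or at a planar end. Applying some $\tau_b$,
we may assume that $y\to0$ there. In a local coordinate $s$ centered at
this point,
$$
p_s=s^l(\alpha+o(1)),\qquad g=s^n(\beta+o(1)),\qquad\alpha\beta\ne0 .
$$
At an interior point $l=0$ and $n\ge1$, by \eqref{eq:fg} and the
similarity principle. At a planar end $l=-2$ and $n\ge2$, by Lemma
\ref{lem:reg}(4). Put $j=n+l+1\ge1$, $s=\varepsilon\omega$ and
$\lambda=\varepsilon^n$, and let $\varepsilon\to0$. We use
\eqref{eq:weier} and $d\zeta=\theta-y\,dx$. After translations, the maps
$\varepsilon^{-j}X_\lambda$, written in the coordinates $(x,y,\zeta)$,
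converge in $C^1_{\rm loc}(\CCC\setminus\{0\})$ to the Euclidean minimal
immersion
$$
2\Re\int\alpha\,\omega^l\big(1-\beta^2\omega^{2n},\ 2\beta\omega^n,\
i(1+\beta^2\omega^{2n})\big)\,d\omega .
$$
Near $\omega=\infty$ this is a graph with $j+n$ sheets over the
$(x,\zeta)$-plane. The heights of two consecutive sheets differ by
$$
\Re\big(\gamma\,\omega^j(e^{2\pi ij/(j+n)}-1)\big)+o(|\omega|^j),
\qquad\gamma\ne0,
$$
which changes sign because $0<j<j+n$. So the limit has a transversal
self-intersection, and so does $X_\lambda$ for small $\lambda$. This
contradicts Lemma \ref{lem:embedded}.

Thus all ends are catenoidal, and $y:\Sigma\to\RRR$ is proper and has no
critical points. Hence $\Sigma$ is an annulus, conformally $\Cyl$. Choose
the orientation and the coordinate so that $y\to+\infty$ and $g\to0$ as
$v\to+\infty$. The function $f$ has no zero on $\Cyl$ and has winding
number $-1$. If $g$ tended to $0$ at the lower end too, Lemma
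\ref{lem:reg}(1) in the coordinate $-w$ would give winding number $+1$.
So $g\to\infty$ there, and the data $(-\bar f\bar g^2,-1/\bar g)$ of the
opposite orientation satisfy \eqref{eq:reg} on that end.

Models have no critical points of $y$, by Lemma \ref{lem:model}. By
compactness, $|fg|\approx1$ and $|\nabla\log(fg)|\lesssim1$ on both ends.
Writing $f=(fg)^2/(fg^2)$, we see that $(f,g)$ satisfies \eqref{eq:reg}
on all of $\Cyl$. The holomorphic function $Q$ is bounded at both ends,
so it is constant, and it is nonzero because the ends are catenoidal.
Therefore $(f,g)$ is itself a positive model. By Proposition
\ref{prop:cat}, $\Sigma$ is the image of some $\mathcal C_k$ under a map
$\tau_b$ and translations in $x$ and $\zeta$. \qed

\subsection{Remark}
The area condition cannot be omitted from Theorem \ref{thm:main}. The
horizontal plane $z=0$, one of the ruled surfaces of \cite{KKLSY}, has
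$r^2K\to-2$ and cubic area growth. We do not know whether the curvature
condition can be omitted. Theorem \ref{thm:ftc} is close to optimal, in
that the embedded surfaces $\mathcal C_k$ satisfy
$\int_{\{r<R\}}|K|=O(\log R)$. It leaves open whether there are
nonembedded complete minimal surfaces of finite total curvature, which
would have to have nonparallel ends.

\end{document}
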